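\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\gen}{\mathbf{g}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\an}{\mathrm{An}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Anisotropic min--max surfaces]{Genus bounds and removable singularities for anisotropic min--max surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the min--max theorem of Simon and Smith, with its genus bounds, to every smooth even elliptic integrand on a closed orientable $3$--manifold. In particular, every Finsler $3$--sphere contains a smooth embedded minimal $2$--sphere. De Rosa, Halavati and Wang obtained min--max surfaces with at most one singular point, and could remove it only for restricted classes of integrands. We first bound the genus around that point by lifting loops, following the method of Simon, De Lellis and Pellandini. In the second part of the paper we show that isolated singularities of finite genus are removable for all such integrands.
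\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Anisotropic min--max surfaces}
Let $M$ be a closed orientable $3$--manifold with an auxiliary Riemannian metric. An \emph{even elliptic integrand} is a function $F:TM\to[0,\infty[$, smooth and positive off the zero section, such that $F(x,t\nu)=|t|F(x,\nu)$ and $D^2_\nu F(x,\nu)$ is positive definite on $\nu^\perp$. The energy of a surface with unit normal $\nu$ is
$$
\FF(\Sigma)=\int_\Sigma F(x,\nu)\,d\haus^2 ,
$$
and its critical points are called \emph{$F$--minimal}.

When $\FF$ is the area, Simon and Smith proved that min--max over isotopies yields a smooth embedded minimal surface (see \cite{Sm} and \cite{CD}). Its genus was estimated by De Lellis and Pellandini \cite{DP}, and then optimally by Ketover \cite{K}. One consequence is that every Riemannian $3$--sphere contains an embedded minimal $2$--sphere. Our concern is whether these results hold for every $F$. We use the sweepouts of \cite{DP}.

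\begin{definition}\label{d:family}
A \emph{smooth family} is a family $\{\Sigma_t\}_{t\in[0,1]}$ of closed subsets of $M$, continuous in the Hausdorff topology and with $\FF(\Sigma_t)$ continuous, for which there are finite sets $T\subset[0,1]$ and $P\subset M$ such that:
\begin{itemize}
\item for $t\notin T$, $\Sigma_t$ is a closed orientable surface depending smoothly on $t$;
\item for $t\in T$, $\Sigma_t\setminus P$ is a surface and $\Sigma_\tau\to\Sigma_t$ smoothly off $P$ as $\tau\to t$.
\end{itemize}
A set $\Lambda$ of smooth families is \emph{saturated} if the cardinality of $P$ is bounded on $\Lambda$, and $\{\psi(t,\Sigma_t)\}\in\Lambda$ whenever $\{\Sigma_t\}\in\Lambda$ and $\psi(t,\cdot)$ is a smooth path of diffeomorphisms isotopic to the identity. It has \emph{genus at most $g$} if this is true of all its slices with $t\notin T$.
\end{definition}

Set $m_0(\Lambda)=\inf_\Lambda\max_t\FF(\Sigma_t)$. A \emph{min--max sequence} is a sequence of slices $\Sigma^j=\Sigma^j_{t_j}$ of families in $\Lambda$ such that both $\FF(\Sigma^j)$ and $\max_t\FF(\Sigma^j_t)$ tend to $m_0(\Lambda)$.

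The main obstacle for general $F$ is that the monotonicity formula is essentially peculiar to the area \cite{Al}. De Philippis and De Rosa \cite{DD} constructed $F$--minimal surfaces with at most one singular point. With Li \cite{DDL} they removed this point by means of nested sweepouts. Neither construction controls the topology.

De Rosa, Halavati and Wang \cite{DHW} then developed the theory over isotopies. Their min--max surface is again smooth away from at most one point, and they prove the genus bound when it is smooth everywhere. They remove the point under either of two further assumptions:
\begin{itemize}
\item the largest eigenvalue of $D^2_\nu F|_{\nu^\perp}$, over all unit vectors $\nu$, is less than $8$ times the smallest;
\item the distance from the point satisfies a differential inequality for the Jacobi operator, as it does under a $C^3$ pinching condition on $F$.
\end{itemize}
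See also the account in \cite{DR}, and \cite[Section 10]{DH} for integrands close to the area. To our knowledge the general case has remained open, even for spheres in $\Sp^3$.

\subsection{Genus bounds and the singular point}
We show that no further assumption is needed. Below, $\mathcal O$ and $\mathcal N$ denote the orientable and the non--orientable components of the limit. The genus $\gen$ counts handles in the first case and cross caps in the second.

\begin{theorem}\label{t:main}
Let $F$ be any even elliptic integrand on $M$, and let $\Lambda$ be a saturated set of genus at most $g$ with $m_0(\Lambda)>0$. Then some min--max sequence converges, as varifolds, to $\sum_i n_i\Gamma^i$, where the $n_i$ are positive integers and the $\Gamma^i$ are disjoint, connected, closed, smooth embedded $F$--minimal surfaces. Moreover $\sum_i n_i\FF(\Gamma^i)=m_0(\Lambda)$ and
\begin{equation}\label{e:genus}
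\sum_{\Gamma^i\in\mathcal O}n_i\,\gen(\Gamma^i)+\frac12\sum_{\Gamma^i\in\mathcal N}n_i\,(\gen(\Gamma^i)-1)\;\le\; g .
\end{equation}
\end{theorem}

\begin{corol}\label{c:sphere}
If $M$ has Heegaard genus $g$, it contains a closed smooth embedded $F$--minimal surface which is either orientable of genus at most $g$, or non--orientable of genus at most $2g+1$. If $M=\Sp^3$, this surface is a $2$--sphere. In particular, every smooth strongly convex Finsler metric on $\Sp^3$ admits an embedded $2$--sphere which is minimal for the Holmes--Thompson area.
\end{corol}

\begin{proof}
Saturate the level sets of a Morse function associated with the Heegaard splitting. Since $\FF$ is comparable to the area, $m_0>0$ (see \cite[Proposition 1.4]{DP}), and Theorem \ref{t:main} applies. Closed surfaces in $\Sp^3$ are orientable.

The Holmes--Thompson integrand measures projections of the dual unit ball. By Cauchy's formula it equals $\int_{\Sp^2}|n\cdot\nu|f(x,n)\,dn$ with $f$ smooth and positive. It is therefore even, and its Hessian at a unit vector $\nu$ in a direction $v\perp\nu$ is $2\int_{\Sp^2\cap\nu^\perp}(n\cdot v)^2f>0$.
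\end{proof}

In \cite{DHW} smoothness is obtained from stability, and the genus is estimated afterwards. We work in the opposite order. The central idea of \cite{DP}, which goes back to Simon, is that loops on the limit can be lifted to almost minimizing approximations. This requires smoothness only along the loop, so it bounds the genus of a punctured neighborhood of the singular point. The genus bound then takes the place of the monotonicity formula, through the following theorem. The genus of an open surface is the supremum of the genera of its compact subsurfaces.

\begin{theorem}\label{t:remove}
Let $F$ be any even elliptic integrand on a ball $B$, and let $p\in B$. Let $\Sigma$ be an $F$--minimal surface of finite genus, without boundary and properly embedded in $B\setminus\{p\}$. Then the closure of $\Sigma$ in $B$ is a smooth embedded $F$--minimal surface.
\end{theorem}

Nothing is assumed about the stability, the area, the curvature or the number of ends of $\Sigma$. For the area functional, results of this type are classical and can be reached through monotonicity; see \cite{G} and \cite{MPR}. For elliptic integrands, the closest earlier work is White's compactness and removability theory \cite{W}, which rests on control of the total curvature. Our main task is to obtain that control in the presence of the singular point.

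\begin{remark}
Theorem \ref{t:main} uses the preprint \cite{DHW}, through the statements collected in Theorem \ref{t:DHW}. Theorem \ref{t:remove} and our lifting lemma (Proposition \ref{p:lift}) are independent of it.

Lifting lemmas appear in \cite{DP}, \cite{K} and, for smooth anisotropic limits, in \cite{DHW}. Our proof uses the squeezing deformation of \cite{CD} and \cite{DP}, but needs no boundary regularity. The count of critical points in Section \ref{s:count} is in the tradition of Rad\'o's lemma; see Hoffman, Mart\'in and White \cite{HMW}, who also treat finitely many exceptional points. Averaging such a count over directions is the method of \cite{Mi}. Other borrowed ideas are credited where they occur.
\end{remark}

\subsection{An example}
Let $c_r$, $0<r<1$, be simple closed curves on the unit sphere whose lengths tend to infinity as $r\downarrow0$. If they vary slowly enough, $\bigcup_r r\,c_r$ is an embedded annulus with finite area and infinite density at the origin. Thus bounds on genus and area do not by themselves prevent sheets from accumulating, which is the danger pointed out in \cite{DHW}.

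The equation enters as follows. On a surface of finite genus, a height function can have many saddles only if it has many local extrema, possibly located at the puncture. On an $F$--minimal surface a barrier excludes the extrema at the puncture, and the others are few on average.

\subsection{Plan of the paper}
Section \ref{s:prel} fixes the notation and states what we take from \cite{DHW}. Section \ref{s:over} deduces Theorem \ref{t:main} from the lifting lemma and Theorem \ref{t:remove}. The lifting lemma is proved in Sections \ref{s:slices} and \ref{s:turn}, and Theorem \ref{t:remove} in Sections \ref{s:area}, \ref{s:count} and \ref{s:plane}. Section \ref{s:cons} comments on the hypotheses. The appendix contains a standard curvature estimate.

\section{Preliminaries and statement of the result}\label{s:prel}

\subsection{Notation}
We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $\an(x,s,t)=B_t(x)\setminus\overline B_s(x)$. Isotopies $\psi_\tau$, $\tau\in[0,1]$, are smooth and start at the identity. The second fundamental form is $A(X,Y)=\langle D_XY,\nu\rangle$, and $K=K^+-K^-$ is the Gauss curvature.

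In a chart, $\FF$ is again given by an even elliptic integrand, with respect to the Euclidean normal and area. We still call it $F$, and all local computations are Euclidean. A surface properly embedded in a punctured ball or in an annulus is two--sided, because these sets are simply connected.

\subsection{First variation and maximum principle}
Set $\xi(x,\nu)=D_\nu F(x,\nu)$. A surface $\Sigma$ is $F$--minimal if
\begin{equation}\label{e:first}
\int_\Sigma \Big[D_xF\cdot X+F\operatorname{div}X-\nu\cdot(DX\,\xi)\Big]=0
\end{equation}
for all compactly supported vector fields $X$. Only tangential derivatives of $X$ enter the integrand, so Lipschitz fields are admissible. Equivalently,
\begin{equation}\label{e:pde}
\langle a,A\rangle=h,\qquad a=D^2_\nu F|_{T\Sigma},\quad h=\textstyle\sum_i\partial_{x_i}\partial_{\nu_i}F .
\end{equation}
We fix $\lambda\in\,]0,1]$ with $\lambda\le a\le\lambda^{-1}$ and $|h|\le\lambda^{-1}$ on the chart. Squaring \eqref{e:pde} in a principal frame gives $\lambda^2|A|^2+2a_{11}a_{22}K\le\lambda^{-2}$. Hence
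\begin{equation}\label{e:K}
K^+\le C,\qquad |A|^2\le C-CK .
\end{equation}
At a local maximum of $|x|$ we have $A\ge|x|^{-1}\mathrm{Id}$ for the inward normal. Therefore
\begin{equation}\label{e:max}
|x|\text{ has no local maximum on }\Sigma\cap B_{\lambda^2}.
\end{equation}

Since $F$ is even, two $F$--minimal graphs over the same plane solve the same smooth elliptic equation. The strong maximum principle and unique continuation thus apply to their difference.

\subsection{Curvature estimates}
The next lemma is of Choi--Schoen type (cp.\ \cite{ChS} and \cite{W}). A proof is in Appendix \ref{a:eps}.

\begin{lemma}\label{l:eps}
There are $\eps_0,\rho_0,C>0$, depending on $F$, with the following property. Let $\rho\le\rho_0$, let $\Sigma$ be $F$--minimal and properly embedded in a neighborhood of $\overline B_\rho(x)$, and let $x\in\Sigma$. If $\int_{\Sigma\cap B_\rho(x)}|A|^2\le\eps_0$, then
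$$
\rho^2|A|^2(x)\le C\int_{\Sigma\cap B_\rho(x)}|A|^2+C\rho^2 .
$$
\end{lemma}

We also recall (see \cite[Section 2.3]{DDL}) that a two--sided stable $F$--minimal surface satisfies, for compactly supported $\varphi$,
\begin{equation}\label{e:stab}
\int\varphi^2|A|^2\le C\int|\nabla\varphi|^2+\varphi^2 .
\end{equation}

\subsection{Almost minimizing sequences}
Fix $\Lambda$ as in Theorem \ref{t:main}. Given a surface $\Sigma$ and an open set $U$, let $\mathfrak{Is}_j(U,\Sigma)$ be the set of isotopies supported in $U$ with $\FF(\psi_\tau\Sigma)\le\FF(\Sigma)+1/(8j)$ for all $\tau$. We call $\Sigma$ \emph{$1/j$--a.m.\ in $U$} if none of them has $\FF(\psi_1\Sigma)\le\FF(\Sigma)-1/j$.

\begin{definition}
A sequence $\Sigma^j$ of slices of families in $\Lambda$ is \emph{a.m.\ in small annuli} if it converges to an $F$--stationary varifold and there is a function $r:M\to\,]0,\infty[$ such that, whenever $0<s<t<r(x)$, $\Sigma^j$ is smooth and $1/j$--a.m.\ in $\an(x,s,t)$ for $j$ large.
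\end{definition}

\begin{theorem}[De Rosa--Halavati--Wang \cite{DHW}]\label{t:DHW}
Let $F$ be any even elliptic integrand.
\begin{itemize}
\item[(i)] There is a min--max sequence which is a.m.\ in small annuli.
\item[(ii)] The limit $V$ of a sequence $\Sigma^j$ which is a.m.\ in small annuli is, off a finite set, a smooth embedded $F$--minimal surface with integer multiplicities.
\item[(iii)] Let $\an$ be one of these annuli and let $j$ be large. Suppose that $\psi^k_1\Sigma^j$ is a minimizing sequence for $\FF$ over $\mathfrak{Is}_j(\an,\Sigma^j)$ and converges to a varifold $V^j$. Then in $\an$ the varifold $V^j$ is a smooth, properly embedded, stable $F$--minimal surface with integer multiplicities.
\item[(iv)] If the limit of the sequence in {\rm (i)} is smooth everywhere, then it satisfies \eqref{e:genus}.
\end{itemize}
\end{theorem}

Items (i)--(iii) are the steps in the proof of the min--max theorem of \cite{DHW}, in Sections 4.2 and 4.3 there. They follow the scheme of Sections 5 and 7 of \cite{CD}. Item (iv) is the content of Section 4.4 of \cite{DHW}.

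\begin{remark}\label{r:closed}
Passing to a subsequence, we may assume that the exceptional sets $P_j$ of the families converge to a finite set. After decreasing $r$, the closure of each of our annuli misses $P_j$ for $j$ large. Near that closure, a nearby regular slice is a small normal graph over $\Sigma^j$. Hence $\Sigma^j$ agrees in the annulus with a closed orientable surface of genus at most $g$.
\end{remark}

\subsection{Statement of the result}
By (i) and (iv), Theorem \ref{t:main} follows from the next theorem.

\begin{theorem}\label{t:main2}
The limit of any sequence which is a.m.\ in small annuli is a closed smooth embedded $F$--minimal surface with integer multiplicities.
\end{theorem}

\section{Overview of the proof}\label{s:over}

\subsection{The lifting lemma}
We lift loops to sequences of the following kind.

\begin{definition}
A sequence of surfaces $\Delta^k$ is \emph{tight} in an open set $U$ if there are $\beta>0$ and $\eta_k\to0$ such that, for every isotopy $\psi$ supported in $U$,
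$$
\max_\tau\FF(\psi_\tau\Delta^k)\le\FF(\Delta^k)+\beta\quad\Longrightarrow\quad\FF(\psi_1\Delta^k)\ge\FF(\Delta^k)-\eta_k .
$$
\end{definition}

The point is that $\beta$ does not depend on $k$.

\begin{propos}[Lifting lemma]\label{p:lift}
Let $\Delta^k$ be tight in $U$. Assume that it converges in $U$, as varifolds, to a smooth, properly embedded, two--sided surface $\Gamma$ with locally constant positive integer multiplicity. Let $\gamma\subset\Gamma$ be a smooth simple closed curve and let $W$ be a neighborhood of $\gamma$ in $U$. Then, for infinitely many $k$, $\Delta^k\cap W$ contains a closed curve homotopic to $\gamma$ in $W$.
\end{propos}

\subsection{From lifts to genus}
Since $\Gamma$ is not closed, we use intersection numbers in place of the surgery argument of \cite{DP}.

\begin{corol}\label{c:genus}
Suppose in addition that each $\Delta^k$ agrees in $U$ with a closed orientable surface $\hat\Delta^k\subset M$ of genus at most $g$. Then $\gen(\Gamma)\le g$.
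\end{corol}

\begin{proof}
Let $N\subset\Gamma$ be a compact subsurface of genus $l$. It is orientable. Choose simple closed curves $\gamma_1,\dots,\gamma_{2l}$ in its interior with invertible intersection matrix $(\gamma_i\cdot\gamma_{i'})$. Choose also a product neighborhood $N\times[-1,1]\subset U$ meeting $\Gamma$ only in $N\times\{0\}$.

Apply Proposition \ref{p:lift} to each curve in turn, passing to a subsequence each time. We get curves $\tilde\gamma_i\subset\Delta^k$ which are homotopic to $\gamma_i$ in $N\times\,]-\frac12,\frac12[$.

Foliate a neighborhood of $\gamma_i$ in $N$ by parallel curves $\gamma_i^s$. The area of $\Delta^k$ in $N\times\{\frac12\le|z|\le1\}$ tends to zero. So does the measure of the set of pairs $(s,\zeta)$, with $\zeta\in[\frac12,1]$, for which $\gamma_i^s\times\{\pm\zeta\}$ meets $\Delta^k$. For $k$ large we can thus choose annuli $A_i=\gamma_i^s\times[-\zeta,\zeta]$ whose boundaries miss $\hat\Delta^k$.

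The intersection numbers with the $A_i$ define a homomorphism $H_1(\hat\Delta^k;\Z)\to\Z^{2l}$. With suitable orientations it sends $\tilde\gamma_i$ to the $i$--th row of the intersection matrix. Its image therefore has rank $2l$, and $2l\le2g$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main2}}
Let $V$ be the limit of $\Sigma^j$ and let $p$ be one of its finitely many exceptional points. Use normal coordinates centered at $p$. Choose $r_0<\min\{r(p),\lambda^2\}$ so that $\overline B_{r_0}$ contains no other exceptional point, and set $\Gamma=\supp\|V\|\cap B_{r_0}\setminus\{0\}$. We claim that
\begin{equation}\label{e:claim}
\gen(\Gamma)\le g .
\end{equation}
Fix a compact subsurface $N\subset\Gamma$ and annuli $\an\subset\subset\an'\subset\subset B_{r_0}\setminus\{0\}$, centered at $p$, with $N\subset\an$.

\medskip
{\bf Step 1. The replacements have genus at most $g$.}
Fix $j$ large. Let $\Delta^{j,k}$ be a minimizing sequence over $\mathfrak{Is}_j(\an,\Sigma^j)$ with $\FF(\Delta^{j,k})\le\FF(\Sigma^j)$, converging to a varifold $V^j$ as $k\to\infty$. By Theorem \ref{t:DHW}(iii), in $\an$ the varifold $V^j$ is a stable surface $\Gamma^j$ with multiplicities.

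Concatenation of isotopies shows that $\{\Delta^{j,k}\}_k$ is tight in $\an$, with $\beta=1/(8j)$. By Remark \ref{r:closed} and Corollary \ref{c:genus}, $\gen(\Gamma^j)\le g$.

\medskip
{\bf Step 2. Their limit contains $\Gamma$.}
Along a subsequence, $V^j$ converges to a varifold $V'$ which equals $V$ off $\overline{\an}$. If $k(j)$ grows fast enough, $\tilde\Sigma^j=\Delta^{j,k(j)}$ also converges to $V'$.

By concatenation again, $\tilde\Sigma^j$ is $1/j$--a.m.\ in $\an'$. This makes $V'$ stationary in $\an'$. Otherwise the flow of a vector field, for a fixed short time, would decrease $\FF(\tilde\Sigma^j)$ monotonically by a fixed amount for all large $j$. Since $\tilde\Sigma^j=\Sigma^j$ off $\an$, it follows that $V'$ is stationary in $M$ and that $\tilde\Sigma^j$ is a.m.\ in small annuli (cp.\ \cite[Section 4.2]{DP}). By Theorem \ref{t:DHW}(ii), $V'$ is smooth off a finite set $Q$.

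By \eqref{e:max}, each component of $\Gamma$ has points outside $\overline{\an}$, and so shares an open piece with $\supp\|V'\|$. It stays connected when $Q$ is removed. Unique continuation gives $\Gamma\subset\supp\|V'\|$. Hence these two sets agree near each point of $\Gamma\setminus Q$.

\medskip
{\bf Step 3. Conclusion.}
The $\Gamma^j$ have bounded area. By \eqref{e:stab}, the measures $|A|^2\haus^2|_{\Gamma^j}$ are locally bounded in $\an$, and we may assume that they converge. Add to $Q$ the finitely many points of $N$ where the limit measure has an atom of mass at least $\eps_0/2$. Remove small neighborhoods of these points from $N$, to get a compact surface $N'\subset N\setminus Q$ of the same genus.

By Lemma \ref{l:eps}, the $\Gamma^j$ have bounded curvature near $N'$. They thus converge there to $\Gamma$ smoothly, with finite multiplicity. Since $\Gamma$ is two--sided and $\Gamma^j$ is embedded, the sheets are ordered, and each is a graph over a component of $N'$. So $\Gamma^j$ contains a copy of $N'$ for $j$ large. Step 1 gives $\gen(N)\le g$, which proves \eqref{e:claim}.

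By Theorem \ref{t:remove}, $\Gamma$ extends smoothly across $p$. It remains to exclude an atom of $V$ at $p$. Test the stationarity of $V$ with $X=\chi(x/\eps)x$, where $\chi$ is a cutoff equal to $1$ near $0$. At the origin the integrand of \eqref{e:first} equals $2F$. The rest of the integral is bounded by $C\|V\|(B_{C\eps}\setminus\{0\})$, which tends to $0$. Hence $\|V\|(\{p\})=0$. \qed

\section{Proof of Proposition \ref{p:lift}. Part I: Slices by flat spheres}\label{s:slices}

Choose coordinates $(t,s,z)\in\R/\Z\times\,]-1,1[^2$ on a tube contained in $W$, in which $\Gamma=\{z=0\}$ and $\gamma=\{s=z=0\}$. Let $m$ be the multiplicity of $\Gamma$ there. Lengths and areas refer to these coordinates. The constants $C$ do not depend on the parameters $r$, $\delta$, $\sigma$ and $k$ used below.

\subsection{Squeezing}
We use the following topological fact \cite[Lemma C.1]{DP}. Let $S$ be a compact surface in a closed $3$--ball, with boundary on the boundary sphere, and let $\mathcal D$ be a union of disjoint embedded disks with $\partial\mathcal D=\partial S$. Then isotopies supported in the open ball take $S$ arbitrarily close to $\mathcal D$ in the varifold sense.

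\begin{lemma}\label{l:squeeze}
Let $P$ be a smooth compact convex body in the tube, and let $\Delta$ be a surface transversal to $\partial P$. Let $\mathcal D\subset P$ be a union of disjoint embedded disks with $\partial\mathcal D=\Delta\cap\partial P$ and $G:=\FF(\Delta\cap P)-\FF(\mathcal D)>0$. For each $\eta>0$ there is an isotopy $\psi$, supported in the tube, with $\FF(\psi_1\Delta)\le\FF(\Delta)-G+\eta$ and
$$
\FF(\psi_\tau\Delta)\le\FF(\Delta)+C\haus^2(\Delta\cap P)+C\diam(P)\,\haus^1(\Delta\cap\partial P)+\eta\qquad\text{for all }\tau .
$$
\end{lemma}

\begin{proof}
We may assume $\eta<G$. Place the origin in the interior of $P$. By transversality, a preliminary isotopy with arbitrarily small effect on the energy makes $\Delta$ coincide near $\partial P$ with the cone over $\Delta\cap\partial P$. The fact quoted above then gives an isotopy $\varphi$, supported inside $P$, with $\FF(\varphi_1\Delta\cap P)\le\FF(\mathcal D)+\eta/2$.

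Choose $P'=\kappa P$, with $\kappa<1$, so that $\varphi$ is supported in $P'$ and $\Delta$ is conical in $P\setminus P'$. Let $\Theta_\mu$, $0<\mu\le1$, be a smooth family of diffeomorphisms of $P$ which preserve each ray from the origin, are the identity near $\partial P$, and equal $x\mapsto\mu x$ on $P'$. We take $\Theta_1=\mathrm{id}$.

Now follow three paths in turn: $\Theta_\mu$ with $\mu$ going from $1$ to $\mu_0$; then $\Theta_{\mu_0}\circ\varphi_\tau$; then $\Theta_\mu\circ\varphi_1$ with $\mu$ going back to $1$. In $P$, each intermediate surface is the union of $\mu(\varphi_\tau\Delta\cap P')$ and a portion of the cone. The cone has area at most $\diam(P)\haus^1(\Delta\cap\partial P)$. The other part has area at most $C\haus^2(\Delta\cap P)+\eta/C$ along the first and third paths. Along the second path its area is as small as we wish, if $\mu_0$ is small.
\end{proof}

\subsection{The spheres}
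Let $r,\delta>0$ be small and let $t_0\in\R/\Z$. Set
$$
\rho(t,s,z)=\phi_1(t-t_0)+\phi_2(s)+\phi_3(z),
$$
where the $\phi_i\ge0$ are smooth and convex, and:
\begin{itemize}
\item $\phi_1=0$ on $[-r,r]$, and $\phi_1\ge2r$ off $[-2r,2r]$;
\item $\phi_2(s)=|s+r|$ when $|s+r|\ge r/4$;
\item $\phi_3=0$ on $[-\delta r,\delta r]$, and $\phi_3\ge2r$ off $[-2\delta r,2\delta r]$.
\end{itemize}
For $|\sigma|<r/2$, the set $P_\sigma=\{\rho\le r+\sigma\}$ is a smooth convex body of diameter at most $Cr$. Its boundary $Z_\sigma$ contains the rectangle
$$
R_\sigma=\{s=\sigma,\ |t-t_0|\le r,\ |z|\le\delta r\}.
$$
Let $Z^\pm_\sigma=Z_\sigma\cap\{\pm z>0\}$ and $D_\sigma=P_\sigma\cap\Gamma$. Let $\ell(\sigma)\le Cr$ be the length of the equator $\partial D_\sigma$.

We have $F(x,\nu)\le F(x,e_3)|\nu_3|+C|\nu_1|+C|\nu_2|$. On $Z_\sigma^+$, the integral of $|\nu_3|$ is $\haus^2(D_\sigma)\ge r^2$. By convexity, the integrals of $|\nu_1|$ and $|\nu_2|$ are at most $C\delta r^2$. Hence $\FF(Z_\sigma^+)\le(1+Cr+C\delta)\FF(D_\sigma)$. We fix $r$ and $\delta$ so small that, for all $t_0$ and $\sigma$,
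\begin{equation}\label{e:small}
(m-1)\,\FF(Z^+_\sigma)<m\,\FF(D_\sigma)\qquad\text{and}\qquad C_*mr^2<\beta/2 .
\end{equation}
Here $C_*$ is the constant which appears in the next proof.

\begin{lemma}\label{l:slice}
Fix $\sigma$ and drop it from the notation. Assume that every $\Delta^k$ is transversal to $Z$, and that
\begin{equation}\label{e:slice}
\int_{\Delta^k\cap Z}|z|\,d\haus^1\to0,\qquad L_k:=\haus^1(\Delta^k\cap Z)\le m\ell+r .
\end{equation}
Then the curves of $\Delta^k\cap Z$ can be oriented so that a subsequence of the resulting currents $T_k$ converges to $b[[\partial D]]$, for an integer $b\ge m$.
\end{lemma}

\begin{proof}
Fix a disk $Z_0\subset\subset Z^-$. By \eqref{e:slice}, the curves which meet $Z_0$ have total length tending to zero. They bound small disks in $Z$ whose total area tends to zero. Pick a point $q_k\in Z_0$ outside these closed disks.

For each curve of $\Delta^k\cap Z$, take the disk in $Z$ which it bounds and which does not contain $q_k$. Any two of these disks are nested or disjoint. Let $w_k$ be the sum of their characteristic functions, and let $T_k=\partial(w_k[[Z]])$.

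The total variation of $w_k$ is $L_k$, and $w_k=0$ on $Z_0$ outside a set of vanishing measure. By the Poincar\'e inequality and $BV$ compactness, a subsequence converges in $L^1(Z)$. By \eqref{e:slice} the limit is constant on $Z^+$ and on $Z^-$. It is thus $0$ on $Z^-$, and an integer $b\ge0$ on $Z^+$. Therefore $T_k\to b[[\partial D]]$.

Push the disks slightly into $P$, keeping their boundaries fixed and pushing the larger ones further. This gives a union $\mathcal D^k$ of disjoint embedded disks with $\FF(\mathcal D^k)\to b\,\FF(Z^+)$. On the other hand $\FF(\Delta^k\cap P)\to m\,\FF(D)$.

Suppose that $b\le m-1$. By \eqref{e:small} and Lemma \ref{l:squeeze}, for $k$ large we can lower $\FF(\Delta^k)$ by a fixed positive amount. Along the way the energy rises by at most $C_*mr^2+o(1)<\beta$. This contradicts tightness.
\end{proof}

\section{Proof of Proposition \ref{p:lift}. Part II: Closing the curve}\label{s:turn}

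\subsection{Step 1. A slice without excess length}
Choose finitely many centers $t_0$, indexed by $i$, so that every arc of $\R/\Z$ of length at most $r$ lies in one of the intervals $[t_0-r,t_0+r]$. Let $Z^i_\sigma$ and $R^i_\sigma$ be the corresponding spheres and rectangles. Set $L^i_k(\sigma)=\haus^1(\Delta^k\cap Z^i_\sigma)$. The coarea formula and the varifold convergence give
$$
\int L^i_k(\sigma)\,d\sigma\to m\int\ell(\sigma)\,d\sigma,\qquad
\int d\sigma\int_{\Delta^k\cap Z^i_\sigma}|z|\,d\haus^1\to0 .
$$

Pass to a subsequence. For a.e.\ $\sigma$ and every $i$, transversality and the first condition in \eqref{e:slice} then hold. For such $\sigma$, Lemma \ref{l:slice} and the lower semicontinuity of mass give $\liminf_kL^i_k(\sigma)\ge m\ell(\sigma)$.

Apply Fatou's lemma to $\sum_iL^i_k$. We find one such $\sigma$ and a further subsequence along which, for every $i$,
\begin{equation}\label{e:opt}
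L^i_k\to m\ell,\qquad T^i_k\to b_i[[\partial D^i]],\qquad b_i\ge m .
\end{equation}

\subsection{Step 2. A long closed curve}
Consider the annulus $\mathcal A=\{s=\sigma,\ |z|<\delta r\}$. It is covered by the rectangles $R^i$, and $Y_k=\Delta^k\cap\mathcal A$ is a $1$--manifold.

Let $\omega$ be a smooth $1$--form, supported near the center of $R^1$, whose integral over $\partial D^1$ is not zero. Every closed curve $c$ satisfies $|\int_c\omega|\le C_\omega\diam(c)\haus^1(c)$. By \eqref{e:opt}, the curves of $T_k^1$ which meet $\supp\omega$ cannot all have vanishing diameter. So there is $d\in\,]0,r/2[$ such that, for $k$ large, $Y_k$ has a component $c_k$ of diameter at least $3d$.

Since $\int_{Y_k}|z|\to0$, the lower bound on the diameter forces $\sup_{c_k}|z|\to0$. In particular $c_k$ is compact, and hence a simple closed curve.

\subsection{Step 3. The curve does not turn back}
Suppose that $c_k$ is contractible in $\mathcal A$ for infinitely many $k$. Lift it to the universal cover, and let $t_k^*$ be the maximum of $t$ on the lift. Starting at a maximum point, follow the curve in both directions until $t$ first equals $t_k^*-d$. We obtain an arc $\alpha_k$ of length at least $2d$, whose endpoints have the same coordinate $t$. Along a subsequence, all the $\alpha_k$ lie in one rectangle $R^i$.

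Orient $\alpha_k$ as a part of $T^i_k$. Then $[[\alpha_k]]\to0$. Indeed, the $\alpha_k$ have bounded length and $\sup_{\alpha_k}|z|\to0$. So for any smooth form $f_1\,dt+f_2\,dz$, integrating the second term by parts,
$$
\int_{\alpha_k}f_1\,dt+f_2\,dz=\int_{\alpha_k}f_1(t,0)\,dt+o(1)=o(1).
$$
Thus $T^i_k-[[\alpha_k]]$ converges to $b_i[[\partial D^i]]$, which has mass at least $m\ell$. But its mass is at most $L^i_k-2d$, and this tends to $m\ell-2d$. We have a contradiction.

Therefore, for $k$ large, $c_k$ is an essential simple closed curve in $\mathcal A$. With a suitable orientation it is homotopic to $\gamma$ in the tube. \qed

\section{Proof of Theorem \ref{t:remove}. Part I: Area and cones}\label{s:area}

From now on $p=0$, $\Sigma$ is as in Theorem \ref{t:remove}, $0\in\overline\Sigma$, and $g=\gen(\Sigma)$.

\subsection{The area is finite}
We test with fields of the form $\phi(x\cdot e)\,\xi(x,e)$, as is customary for anisotropic maximum principles (cp.\ \cite{SW}), and then average over $e$.

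\begin{lemma}\label{l:area}
For $R$ small, $\haus^2(\Sigma\cap B_R)<\infty$.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be a cutoff supported in $B_{2R}$ and equal to $1$ on $B_R$. For $e\in\Sp^2$ and $\delta>0$, let $\phi=(x\cdot e-\delta)_+$ and $X=\chi\,\phi\,\xi(x,e)$. This field vanishes near $0$, so \eqref{e:first} gives
\begin{equation}\label{e:test}
\int_{\Sigma\cap\{x\cdot e>\delta\}}\chi\,Q\;\le\;C\int_\Sigma(\chi+|\nabla\chi|)\,\phi ,
\end{equation}
where
$$
Q=F(x,\nu)F(x,e)-(\xi(x,e)\cdot\nu)(\xi(x,\nu)\cdot e).
$$
Since $F$ is even and elliptic,
$$
|\xi(x,\nu)\cdot e|\le F(x,e),\qquad |\xi(x,e)\cdot\nu|\le F(x,\nu)-c\,(1-(e\cdot\nu)^2).
$$
Hence $Q\ge c\,(1-(e\cdot\nu)^2)$.

Fix $x$ and set $\tau=(1-\delta/|x|)_+$. The cap $\{e:x\cdot e>\delta\}$ has area $2\pi\tau$, and $\phi\le|x|\tau$ on it. The set $\{e:1-(e\cdot\nu)^2\le\tau/8\}$ has area at most $\pi\tau/2$. Integrating \eqref{e:test} over $e$, we therefore get
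$$
c\int_\Sigma\chi\,\tau^2\le C\int_\Sigma\chi\,|x|\,\tau^2+C\int_\Sigma|\nabla\chi| .
$$
All these integrals are finite, because $\Sigma$ is proper. For $R$ small we absorb the first term on the right. We conclude by letting $\delta\downarrow0$.
\end{proof}

Fix such an $R<\lambda^2$, with $\Sigma$ transversal to $\partial B_R$, and set $S=\Sigma\cap\overline B_R$. Let $k$ be the number of circles in $\partial S$. Fix also radii $r_i\downarrow0$, smaller than $R$, with $\Sigma$ transversal to each $\partial B_{r_i}$.

By \eqref{e:max}, each component of $S$ meets $\partial S$. Likewise, each component of $\Sigma\cap\overline B_{r_i}$ meets $\partial B_{r_i}$, so there are finitely many for each $i$. Let $\mathcal E$ be the countable collection of those components, over all $i$, whose closure contains $0$.

\subsection{The puncture is almost never an extremum}
The next argument slides a catenoid--like barrier, in the manner of the half--space theorem \cite{HM}.

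\begin{lemma}\label{l:cone}
For a.e.\ $e\in\Sp^2$, the function $x\cdot e$ takes both signs on every $E\in\mathcal E$.
\end{lemma}

\begin{proof}
Fix $E\in\mathcal E$. The set $\{e\in\R^3:x\cdot e\ge0\text{ on }E\}$ is a convex cone, and it suffices to show that its interior is empty. If not, after a rotation $E\subset\{x_3\ge\kappa|x|\}$ for some $\kappa\in\,]0,1]$. Write $x=(x',x_3)$.

Let $c=\lambda^2/2$ and $\eps\in\,]0,1[$. Consider the surface of revolution $|x'|=f(x_3)$, where
$$
ff''=c\,(1+f'^2),\qquad f(0)=\eps,\quad f'(0)=0 .
$$
Then $1+f'^2=(f/\eps)^{2c}$. The surface is thus given by $|x_3|=\zeta(|x'|)$, with
$$
\zeta(\varrho)=\int_\eps^\varrho\big((u/\eps)^{2c}-1\big)^{-1/2}\,du\le C\eps^c\varrho^{1-c}.
$$
Fix $\eps$ so small that $\zeta(10/\kappa)<1/2$, and define the solid washer
$$
W=\{\eps\le|x'|\le10/\kappa,\ |x_3|\le\zeta(|x'|)\}.
$$
Its boundary consists of the cylindrical rim $\{|x'|=10/\kappa\}$ and of a piece $T$ of our surface. With respect to the normal pointing out of $W$, the principal curvatures of $T$ are
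$$
k_1=\frac{1}{f\sqrt{1+f'^2}}\ge c_0>0\qquad\text{and}\qquad k_2=-c\,k_1 .
$$
Consequently $\langle a,A_T\rangle\ge\lambda c_0/2$ whenever $\lambda\le a\le\lambda^{-1}$.

Choose $q\in E$ close to $0$, and put $\theta=q_3>0$. We move the washer $y+\theta W$ in two stages. First $y$ goes vertically from $(0,0,-\theta)$ to $(0,0,\theta)$. If $|q'|\ge\theta$ we stop; otherwise $y$ continues horizontally until $|y'|=2\theta$. The initial washer misses $E$, and the final one contains $q$.

No washer contains the origin: in the first stage the origin lies on the axis, and in the second it lies below the washer. The rim always lies in $\{|x'|\ge8\theta/\kappa,\ x_3\le2\theta\}$, and so it misses $E$. For $\theta$ small the washers also miss $\partial E$.

There is therefore a first contact with $E$, at an interior point of $y+\theta T$. At that point $A\ge\theta^{-1}A_T$. By \eqref{e:pde} we get $\lambda^{-1}\ge\lambda c_0/(2\theta)$, which is false for $\theta$ small.
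\end{proof}

\section{Proof of Theorem \ref{t:remove}. Part II: Counting critical points}\label{s:count}

This is the only part of the proof where the genus is used.

\begin{propos}\label{p:total}
$\int_S|A|^2<\infty$.
\end{propos}

\begin{proof}
For $e\in\Sp^2$ let $u=x\cdot e$. Denote by $\mu(e)$ and $s(e)$ the numbers of local extrema and of saddles of $u$ in the interior of $S$. Denote by $n(e)$ the number of critical points of $u|_{\partial S}$. Applying the area formula to the Gauss map of $S$ and to the unit normal bundle of $\partial S$, we get
\begin{equation}\label{e:avg}
\int_{\Sp^2}\mu=2\int_SK^+,\qquad\int_{\Sp^2}s=2\int_SK^-,\qquad\int_{\Sp^2}n<\infty .
\end{equation}
The first integral is finite by \eqref{e:K} and Lemma \ref{l:area}.

\medskip
{\bf Step 1. Generic directions.}
For a.e.\ $e$ the following hold:
\begin{itemize}
\item[(a)] $u$ and $u|_{\partial S}$ are Morse functions, $\nabla^S u\ne0$ on $\partial S$, and $\mu(e)<\infty$;
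\item[(b)] $u$ takes both signs on every $E\in\mathcal E$;
\item[(c)] $0$ is not a critical value of $u$.
\end{itemize}
Property (a) follows from Sard's theorem and \eqref{e:avg}, and (b) is Lemma \ref{l:cone}. For (c), note that at a point where $x\cdot\nu=0$ and $K\ne0$, the gradient of $x\cdot\nu$ is $-Ax\ne0$. Such points therefore form a curve, whose Gauss image is a null set.

Fix such an $e$, and let $t>0$ be a regular value of $u$ and of $u|_{\partial S}$. The set $S^t=S\cap\{u\ge t\}$ stays away from $0$, so it is a compact surface with corners. Let $c_1,\dots,c_q$ be those boundary circles of $S^t$ which miss $\partial S$. They are closed level curves of $u$.

\medskip
{\bf Step 2. We have $q\le g+k+\mu(e)$.}
At most $k$ components of $S\setminus\bigcup c_i$ meet $\partial S$. We claim that any other component $\Omega$ contains a local extremum of $u$.

Suppose not. The closure $\overline\Omega$ is compact and is contained in $\Omega\cup\bigcup c_i\cup\{0\}$. The maximum and the minimum of $u$ on $\overline\Omega$ are then attained on $\bigcup c_i\cup\{0\}$. Since $u$ is not constant on $\Omega$, we conclude that $0\le u\le t$ on $\Omega$ and that $0\in\overline\Omega$.

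Take one of our radii $r_l<t$. The finitely many components of $\Sigma\cap\overline B_{r_l}$ miss the curves $c_i$. So each of them is contained in $\Omega$ or disjoint from it. One of those contained in $\Omega$ has $0$ in its closure. It belongs to $\mathcal E$, and $u\ge0$ on it. This contradicts (b) and proves the claim.

Now form the graph with one vertex for each component of $S\setminus\bigcup c_i$ and one edge for each $c_i$. It has at most $k+\mu(e)$ vertices. The edges outside a spanning forest correspond to a non--separating system of disjoint closed curves in $S$, so there are at most $g$ of them. This gives the bound on $q$.

\medskip
{\bf Step 3. The saddles.}
Every boundary circle of $S^t$ which meets $\partial S$ contains a local maximum of $u|_{\partial S}$. Thus $S^t$ has at most $q+n(e)$ boundary circles, and its Euler characteristic satisfies
$$
\chi(S^t)\ge-2g-q-n(e).
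$$
Build $S^t$ by lowering the level. The Euler characteristic changes by $+1$ at an interior extremum, by $-1$ at a saddle, and by at most $1$ at a critical point of $u|_{\partial S}$. If $s_t$ is the number of saddles in $S^t$, we get $\chi(S^t)\le\mu(e)+n(e)-s_t$. With Step 2,
$$
s_t\le3g+k+2\mu(e)+2n(e).
$$

Let $t\downarrow0$, and repeat the argument with $-e$. By (c),
$$
s(e)\le6g+2k+4\mu(e)+4n(e).
$$
By \eqref{e:avg} this gives $\int_SK^-<\infty$. The proposition now follows from \eqref{e:K} and Lemma \ref{l:area}.
\end{proof}

\section{Proof of Theorem \ref{t:remove}. Part III: The tangent plane}\label{s:plane}

From here the route is known (cp.\ \cite{W} and \cite[Section 5]{DHW}). The decay estimate in Step 2 is that of Simon \cite{Si}. We give the details because we assume no stability and no density bound.

Set $I(r)=\int_{\Sigma\cap B_r}|A|^2$. By Proposition \ref{p:total}, $I(r)\to0$ as $r\downarrow0$. Lemma \ref{l:eps}, applied in $B_{|x|/2}(x)$, gives
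\begin{equation}\label{e:decay}
|x|\,|A|(x)\le C\big(I(2|x|)^{1/2}+|x|\big)\to0\qquad\text{as }x\to0 .
\end{equation}

\subsection{Step 1. The ends}
Let $f=|x|^2/2$. On $\Sigma$ we have
$$
\nabla^2f=\mathrm{Id}+(x\cdot\nu)A=(1+o(1))\,\mathrm{Id}.
$$
So in a small ball $\overline B_{r_0}$, with $\partial B_{r_0}$ transversal to $\Sigma$, all critical points of $f$ are nondegenerate minima. The upward gradient flow from such a minimum sweeps out a disk which is a whole component of $\Sigma\cap\overline B_{r_0}$. There are thus finitely many critical points, and none once $r_0$ is decreased.

Hence $\Sigma\cap\overline B_{r_0}$ is a finite union of annuli $E$, each foliated by the circles $c_r=E\cap\partial B_r$. Along a gradient line, the derivative of $|\nabla f|$ with respect to arclength is $1+o(1)$. Integrating from the puncture, and using $|\nabla f|\le|x|$, we get
\begin{equation}\label{e:radial}
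|\nabla f|=(1+o(1))|x|,\qquad\text{that is,}\qquad x\cdot\nu=o(|x|).
\end{equation}

It follows that $c_r$ has geodesic curvature $(1+o(1))/r$. By the Gauss--Bonnet theorem and Proposition \ref{p:total}, its total geodesic curvature stays bounded. Therefore
\begin{equation}\label{e:length}
\haus^1(c_r)\le Cr,\qquad\haus^2(E\cap B_r)\le Cr^2 .
\end{equation}

\subsection{Step 2. The normal converges}
By \eqref{e:decay} and \eqref{e:length}, $\int_{c_r}|A|\to0$. So for $r$ small the loop $\nu(c_r)$ lies in a small cap of $\Sp^2$. The signed area $J(r)$ which it encloses in that cap satisfies $|J(r)|\le C(\int_{c_r}|A|)^2$.

For $s$ close to $r$, Stokes' theorem gives, with a suitable orientation,
$$
J(r)-J(s)=\int_{E\cap B_r\setminus B_s}K .
$$
By additivity the same holds for all $s<r$. Letting $s\downarrow0$ and using the coarea formula,
$$
\Big|\int_{E\cap B_r}K\Big|\le C\Big(\int_{c_r}|A|\Big)^2\le Cr\int_{c_r}|A|^2\le CrI'(r).
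$$

We sum over the ends and use \eqref{e:K} and \eqref{e:length}. This gives $I\le CrI'+Cr^2$. The function $\tilde I=I+r^2$ thus satisfies $\tilde I\le Cr\tilde I'$, and hence $I(r)\le Cr^{2\alpha}$ for some $\alpha\in\,]0,1[$.

By \eqref{e:decay}, $|A|\le C|x|^{\alpha-1}$. By \eqref{e:radial}, this bound is integrable along the gradient lines of $f$. Since the oscillation of $\nu$ on $c_r$ tends to zero, $\nu$ has a limit at the origin on each end.

\subsection{Step 3. Conclusion}
Fix an end $E$ and rotate so that its limit normal is $e_3$. By \eqref{e:radial}, $x_3=o(|x|)$ on $E$. Over a small punctured disk, the vertical projection of $E$ is then a proper local diffeomorphism, and so a finite covering. Since $E$ is embedded, the sheets are ordered by height, and each is the graph of a function $v$. Both $v$ and $Dv$ tend to $0$ at the origin.

Thus $v$ extends as a $C^1$ function. By a cutoff argument it solves the Euler--Lagrange equation weakly in the whole disk, and by elliptic regularity it is smooth.

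Near $0$, the set $\overline\Sigma$ is therefore a finite union of smooth $F$--minimal disks which meet only at $0$. Two such disks cannot be transversal at $0$. They would then be graphs over a common plane, one above the other and touching at $0$, which the strong maximum principle forbids. So there is exactly one disk. \qed

\section{Considerations on the hypotheses}\label{s:cons}

Theorem \ref{t:remove} does not contain the removability theorems of \cite{DHW}, which assume stability and allow infinite genus. In particular we make no claim about limits of Almgren--Pitts sequences, where no genus bound is available to start from. What isotopy classes provide is the estimate \eqref{e:claim}, and this is why no restriction on the integrand is needed.

The proof of Theorem \ref{t:main2} treats one point at a time. It makes no use of the fact that a one--parameter min--max limit has at most one singular point.

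\appendix
\section{Proof of Lemma \ref{l:eps}}\label{a:eps}

We may assume $A(x)\ne0$. Let $y$ maximize $(\rho-|y-x|)\,|A|(y)$ on $\Sigma\cap\overline B_\rho(x)$. Set $d=\rho-|y-x|$ and $H=|A|(y)$. Then $|A|\le2H$ on $\Sigma\cap B_{d/2}(y)$.

For a small universal constant $c$, put $s=c\min\{d,1/H\}$. A neighborhood of $y$ in $\Sigma$ is the graph of a function $v$ over the disk of radius $s$ in $T_y\Sigma$, with $|Dv|\le1$ and $|D^2v|\le C/s$. By \eqref{e:pde}, $v$ solves a uniformly elliptic equation $a^{ij}v_{ij}=b$. Here $a^{ij}$ and $b$ are bounded and have Lipschitz constant at most $C/s$.

Apply the Schauder estimates and the Poincar\'e inequality to $v$ minus a suitable affine function. We get
$$
sH\le C\big(\|A\|_{L^2(\Sigma\cap B_\rho(x))}+s\big).
$$
If $1/H\le d$, this gives $c\le C(\sqrt{\eps_0}+\rho_0)$, which is false for $\eps_0$ and $\rho_0$ small. Hence $s=cd$, and
$$
\rho\,|A|(x)\le dH\le C\big(\|A\|_{L^2(\Sigma\cap B_\rho(x))}+\rho\big). \qed
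$$

\end{document}
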